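# Hyperbolic embedding and Borel extension for equisingular families of stable pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shentu proved that the base of a strictly birationally admissible family of stable minimal models with quasi-finite moduli map is Picard, Borel and Brody hyperbolic. We prove that it is Kobayashi hyperbolic, and even hyperbolically embedded in its modular compactification. This follows from a Schwarz lemma that is uniform on the whole compact moduli space and also applies to topologically locally trivial families. We deduce an extension theorem across normal crossing divisors, unconditional versions of Shentu's theorems for stacks, and Park's conjecture on Whitney equisingular stable families.

## 1. Introduction

We work over $\mathbb C$. The unit disc is $\Delta$, and $\Delta^*=\Delta\setminus\{0\}$.

### 1.1. Previous results

For moduli of canonically polarized manifolds, Viehweg–Zuo [VZ] proved Brody hyperbolicity. To–Yeung [TY] proved Kobayashi hyperbolicity of effectively parametrized families; see also [Schu]. Deng [De] extended this to minimal manifolds of general type, and Wei–Wu [WW] studied log smooth pairs.

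Deng–Lu–Sun–Zuo [DLSZ] proved the big Picard theorem for smooth families with semi-ample canonical bundle. In their introduction they ask whether the KSBA compactification gives a hyperbolic embedding, as the Baily–Borel compactification does in Borel's theorem [Bo].

For singular fibres, Shentu [S2, Theorem 1.1] proved Picard, Borel and Brody hyperbolicity for strictly birationally admissible families of stable minimal models with quasi-finite moduli map. For general strata of the moduli stack, the corresponding statements depend on a uniformisability conjecture [S2, Conjecture 1.4]. Related algebraic hyperbolicity and boundedness results are in [S1, S3].

Park [Pa] proved that the base of a maximally varying Whitney equisingular family is of log general type when the fibres have Gorenstein rational singularities and good minimal models. He conjectured the same for all KSB-stable families [Pa, Conjecture 1.5].

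### 1.2. Setting

Let $\mathcal M$ be a reduced proper Deligne–Mumford stack with coarse space $M$. Let $\pi:(\mathcal X,\mathcal B)\to\mathcal M$ be a stable family of relative dimension $d\ge1$ with rational coefficients [Ko]. Thus the fibres are slc, and $K_{\mathcal X/\mathcal M}+\mathcal B$ is $\mathbb Q$-Cartier and relatively ample.

Fix $r$ such that $\mathcal L=\mathcal O(r(K_{\mathcal X/\mathcal M}+\mathcal B))$ is a line bundle, very ample and without higher cohomology on the fibres. Put $\lambda=\det\pi_*\mathcal L$. We assume that some power $\lambda^b$ descends to a very ample line bundle $H$ on $M$, and use it to embed $M\subset\mathbb P^w$.

For large and divisible $r$, this covers the following stacks with their reduced structures:

- the KSBA moduli stacks [Ko, KP, PX];
- Birkar's stacks of stable minimal models $(X,B),A$, with $\mathcal B=B+aA$ for a small rational $0<a\le1$; see [Bi] and [S2, §3.2].

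Let $\mathcal D\subset\mathcal X$ be the union of $\operatorname{Supp}\mathcal B$ and the non-smooth locus of $\pi$. It is nowhere dense in every fibre. Outside $\mathcal D$ we have $\mathcal L=\omega_{\mathcal X/\mathcal M}^{r}$.

Let $(X,D,L)$ be the pull-back of these data to a disc $U$. Consider two conditions.

**(T)** Every point of $X$ has a neighbourhood $O$ such that $(O,O\cap D)$ is homeomorphic, over a disc $U'\subset U$, to a product $(O_0,D_0)\times U'$.

**(R)** There are a smooth projective morphism $Y\to U$, a relative simple normal crossing (snc) divisor $D_Y$, and a bimeromorphic map $Y\dashrightarrow X$ over $U$ with the following property. For all but countably many $t$, every section of every positive power of $L|_{X_t}$ pulls back to a pluricanonical form holomorphic on $Y_t\setminus D_Y$. Here $Y$ may be disconnected.

**Definition 1.1.** A holomorphic map $\xi:S\to\mathcal M$ from a reduced complex space or stack is *equisingular* if, for every holomorphic $\gamma:\Delta\to S$, the family defined by $\xi\circ\gamma$ satisfies (T) or (R) near each point of $\Delta$.

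**Lemma 1.2.** *The following families are equisingular:*

1. *strictly birationally admissible families of stable minimal models, as in [S2];*
2. *Whitney equisingular KSB-stable families, as in [Pa];*
3. *log smooth stable families, including smooth families of canonically polarized manifolds.*

*Proof.* (1) By definition there are an snc family $(X',B')\to S$ and a birational map over $S$ that restricts to a log birational map $(X_s,B_s+A_s)\dashrightarrow(X'_s,B'_s)$ on every fibre. Pull back to a disc. Let $Y$ be the normalization of the pull-back of $X'$, and let $D_Y$ be the union of the conductor and the preimage of $\operatorname{Supp}B'$. Log birational pairs have the same log pluricanonical forms in divisible degrees. Since $a\le1$, condition (R) follows.

(2) Here the base is smooth, and $X$ has a Whitney stratification with strata smooth over the base. Take the strata connected. Multiplicity is constant along them [Hi], so $\operatorname{Sing}X$ is a union of strata. At a smooth point of $X$ the projection is submersive, so $D=\operatorname{Sing}X$. Thom's first isotopy lemma gives a local trivialization of $(X,D)$, which pulls back to any disc. Thus (T) holds.

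(3) Take $Y=X$ in (R). ∎

### 1.3. New results

**Theorem A (uniform Schwarz lemma).** *There is a constant $C$, depending only on the data in §1.2, with the following property. For every equisingular $\xi:S\to\mathcal M$ and every holomorphic $\gamma:\Delta\to S$, the induced map $f:\Delta\to M\subset\mathbb P^w$ satisfies*
$$\|f'(t)\|_{\rm FS}\le \frac{C}{1-|t|^2}.$$

**Theorem B (hyperbolic embedding).** *Let $S$ be a reduced separated scheme of finite type with a quasi-finite equisingular morphism to $\mathcal M$. Let $\overline S$ be any compactification of $S$ that is finite over $M$. For a suitable projective embedding of $\overline S$ and some $c>0$, the Kobayashi pseudodistance satisfies*
$$d_S\ge c\,\operatorname{dist}_{\rm FS}.$$
*Thus $S$ is Kobayashi hyperbolic and hyperbolically embedded in $\overline S$. Every holomorphic map $(\Delta^*)^p\times\Delta^q\to S$ extends holomorphically to $\Delta^{p+q}\to\overline S$.*

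Such an $\overline S$ exists by Zariski's main theorem. Extendability of a punctured disc does not depend on the projective compactification. So Theorem B, with Theorem C(2) below, contains [S2, Theorem 1.1]. It weakens the hypothesis and strengthens the conclusion. To my knowledge, the hyperbolic embedding is new even for smooth canonically polarized fibres, where it answers the question of [DLSZ].

**Theorem C (extension and algebraicity for stacks).**

1. *If $\xi:(\Delta^*)^p\times\Delta^q\to\mathcal M$ is equisingular, its coarse moduli map extends holomorphically to $\Delta^{p+q}\to M$. After a base change $z_i\mapsto z_i^\nu$ for $i\le p$, the map $\xi$ itself extends over a neighbourhood of the origin.*
2. *Every equisingular holomorphic map from a reduced algebraic stack of finite type to $\mathcal M$ is algebraic.*
3. *Every equisingular map $\mathbb C\to\mathcal M$ has constant coarse moduli map.*

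Part (1) is stable reduction without blowing up the base; for curves, compare [dJO]. Theorem C shows that every birationally admissible stratum has the three stack-theoretic properties proved for strata of $\overline{\mathcal M}_{g,n}$ in [S2, Corollary 1.3]. We neither use nor prove the uniformisability conjecture.

**Theorem D.** *Let $V$ be a smooth irreducible variety with an equisingular morphism to $\mathcal M$ such that $V\to M$ is generically finite onto its image. Then $V$ is of log general type. In particular, [Pa, Conjecture 1.5] holds.*

### 1.4. Method

The determinant section and the cyclic covers below come from Viehweg and Viehweg–Zuo [VZ]. The use of Hodge modules follows Popa–Schnell [PS] and Park [Pa]. The idea of combining all iterates of a Higgs field in one curvature estimate comes from [TY, Schu, De].

There are two main additional ingredients. The first is a Hodge norm that is bounded *above and below* on all of $M$ (§2). It was suggested by the boundedness of Weil–Petersson potentials [SSW]. The second is a local vanishing argument that requires neither simultaneous resolution nor Gorenstein singularities (§4).

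## 2. A fibre integral with two-sided bounds

Fix continuous Hermitian metrics $|\cdot|_h$ on the line bundles that occur. They exist because powers of these bundles descend to coarse spaces. On $H$ use the Fubini–Study metric.

For an $m$-canonical form $s$, the notation $|s|^{2/m}$, without subscript, means the associated measure. If $\ell$ is a local generator of $\mathcal L$, then
$$\mu_x=|\ell|^{2/r}\big/|\ell|_h^{2/r}$$
is a well-defined measure on $X_x\setminus D_x$. Its mass may be infinite.

**Lemma 2.1.** *Let $\iota$ be a section of a line bundle on $\mathcal X$ that vanishes on $\mathcal D$. For every $\varepsilon>0$,*
$$\sup_{x\in M}\int_{X_x\setminus D_x}|\iota|_h^\varepsilon\,\mu_x<\infty .$$

*Proof.* The stack $\mathcal M$ has a finite cover by a projective scheme [LMB, 16.6]. By Noetherian induction, it suffices to consider the pull-back $X\to T$ to an integral projective variety and to bound the integral over a dense Zariski open subset of $T$. Let $\omega$ be a Fubini–Study form on $X$.

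*First estimate.* Take an affine open subset of $X$ on which the bundles are trivial. Let $x_1,x_2,\dots$ generate its coordinate ring, and let the function $\varphi$ represent $\iota$. On the affine set $\{\varphi\ne0\}$, the relative forms $(dx_J)^r$ with $|J|=d$ generate $L$. Clearing denominators gives there
$$\varphi^{k}\ell=\sum_Jg_J\,(dx_J)^r,$$
with $g_J$ regular on the whole chart. By compactness there are $\kappa,C>0$, independent of $t\in T$, such that
$$|\iota|_h^\kappa\,\mu_t\le C\,\omega^d|_{X_t}.\tag{2.1}$$

*Second estimate.* We may treat each irreducible component $X_1$ of $X$ separately. It dominates $T$ by flatness. Weak toroidalization [ADK, Theorem 1.1] gives projective birational morphisms $Y\to X_1$ and $T'\to T$, with $Y$ and $T'$ smooth, and a compatible toroidal morphism
$$(Y,D_Y)\to(T',D_{T'}).$$
Both boundaries are snc, and $D_Y$ contains the preimages of $D$ and $D_{T'}$.

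By local stability, the pair $(X_{T'},B_{T'}+\pi^*D_{T'})$ is slc [Ko, Corollary 4.55]. Let $\zeta$ locally generate $\omega_{T'}(D_{T'})$. Then $\ell\otimes\zeta^r$ has poles of order at most $r$ on $Y$, and none outside $D_Y$. Hence $\ell$ pulls back to a regular section of $(\Omega^d_{Y/T'}(\log))^{r}$.

Cover $Y$ by finitely many relatively compact analytic charts in which $Y\to T'$ is monomial in coordinates $y_i$, and $D_Y=\{\prod y_i=0\}$. Some coordinates may be units. Outside $D_Y$, each fibre is an open subset of a coset of a fixed $d$-dimensional subgroup $\mathsf K$ of a torus. A nonzero invariant $d$-form $\eta$ on these cosets generates $\Omega^d_{Y/T'}(\log)$. Therefore
$$\mu_t\le C|\eta|^2.\tag{2.2}$$

*Conclusion.* For $|J|=d$, put $y_J=\prod_{i\in J}y_i$. On the fibres, $dy_J:=\bigwedge_{i\in J}dy_i$ equals $c_Jy_J\eta$ for a constant $c_J$. Thus $\omega^d\le C\sum_{c_J\ne0}|y_J|^2|\eta|^2$. For $0<\alpha<1$, inequalities (2.1) and (2.2) give
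$$|\iota|_h^{\kappa\alpha}\mu_t=(|\iota|_h^\kappa\mu_t)^\alpha\mu_t^{1-\alpha}\le C\sum_{c_J\ne0}|y_J|^{2\alpha-2}|dy_J|^2 .$$

If $c_J\neq0$, the projection $\mathsf K\to(\mathbb C^*)^J$ has finite kernel. The integral of the $J$-th term over a fibre is then at most a fixed multiple of its integral over a bounded polydisc in $\mathbb C^J$, which is finite. For general $t$, the fibre $Y_t$ is birational to $(X_1)_t$. This proves the lemma for small $\varepsilon$, and hence for all $\varepsilon$. ∎

Let $N=\operatorname{rank}\pi_*\mathcal L$ and $n=Nd$. Let $\mathcal P$ be the $N$-fold fibre product of $\mathcal X$ over $\mathcal M$. Put $\mathcal L_{\mathcal P}=\mathcal L^{\boxtimes N}$, and let $\mathcal D_{\mathcal P}$ be the union of the $N$ preimages of $\mathcal D$.

**Proposition 2.2.** *There are an integer $k>0$, finitely many sections $s_I\in H^0(\mathcal P,\mathcal L_{\mathcal P}^k\otimes H^{-1})$ vanishing on $\mathcal D_{\mathcal P}$, and a constant $\Lambda\ge1$ with the following property. With $m=rk$, for all $x\in M$ and $e\in H_x$,*
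$$\Lambda^{-1}|e|_h^{2/m}\le F(e):=\sum_I\int_{P_x}|s_I(e)|^{2/m}\le\Lambda|e|_h^{2/m}.\tag{2.3}$$

*Proof.* For a local frame $e_1,\dots,e_N$ of $\pi_*\mathcal L$, the expression
$$\delta=\det(e_i(x_j))\otimes(e_1\wedge\dots\wedge e_N)^{-1}$$
defines a global section of $\mathcal L_{\mathcal P}\otimes\lambda^{-1}$. It is not identically zero on any fibre.

For $c\gg0$, a power of $\mathcal L\otimes\lambda^c$ descends to an ample bundle on the coarse space of $\mathcal X$. Hence some $(\mathcal L\otimes\lambda^c)^l$ has finitely many sections $\iota_i$ whose common zero set is exactly $\mathcal D$. For $I=(i_1,\dots,i_N)$, set
$$s_I=\delta^{Ncl+b}\cdot(\iota_{i_1}\boxtimes\dots\boxtimes\iota_{i_N}),\qquad k=Ncl+b+l .$$
Since $|\delta|_h$ is bounded, the upper bound follows from Lemma 2.1 and Fubini's theorem.

On each fibre, some $s_I$ is nonzero at a point outside $\mathcal D_{\mathcal P}$. The family is smooth at that point. Integrating over a small relative coordinate polydisc gives a positive lower bound on all nearby fibres. Compactness of $M$ finishes the proof. ∎

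## 3. A Schwarz lemma

Consider a polarized variation of Hodge structure over a domain with coordinate $t$. Let $\theta$ be its Higgs field evaluated on $\partial_t$. Griffiths' curvature formula implies, for a holomorphic section $u$ of a Hodge bundle, that
$$\partial_t\partial_{\bar t}\log\|u\|^2\ge\frac{\|\theta^*u\|^2-\|\theta u\|^2}{\|u\|^2}\quad\text{where }u\ne0.\tag{3.1}$$

**Lemma 3.1.** *Let $\Sigma\subset\Delta$ be finite. Consider a polarized variation on $\Delta\setminus\Sigma$ with Hodge types $(n-j,j)$, $0\le j\le n$, and a holomorphic section $\sigma$ of type $(n,0)$. Let $g:\Delta\to\mathbb C^{w+1}\setminus\{0\}$ be holomorphic, and let $\varepsilon>0$ and $\Lambda\geq 1$. Assume:*

- *$\Lambda^{-1}\le\|\sigma\|^2\|g\|^{2\varepsilon}\le\Lambda$;*
- *$\|\theta^j\sigma\|=O(|t-p|^{-\eta})$ as $t\to p$, for all $p\in\Sigma$, all $j$ and all $\eta>0$.*

*Then*
$$\|\theta^j\sigma\|^2\|g\|^{2\varepsilon}\le\Lambda(n+1)^{2j}(1-|t|^2)^{-2j}.\tag{3.2}$$
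*Moreover, $\|[g]'(0)\|_{\rm FS}\le C(n,\Lambda,\varepsilon)$. The constant does not depend on $\Sigma$ or on the rank of the variation.*

*Proof.* Put $\sigma_j=\theta^j\sigma$ and $a_j=\|\sigma_j\|^2/\|\sigma_{j-1}\|^2$, with $a_0=a_{n+1}=0$. For $j\ge1$, Cauchy–Schwarz gives $\|\theta^*\sigma_j\|\,\|\sigma_{j-1}\|\ge\|\sigma_j\|^2$. Thus, wherever $\sigma_j\ne0$,
$$\partial_t\partial_{\bar t}\log\|\sigma_j\|^2\ge a_j-a_{j+1}.\tag{3.3}$$

Choose $R<1$ so that the circle $|t|=R$ avoids $\Sigma$. Set
$$\rho=\frac{R^2}{(R^2-|t|^2)^2},\qquad b_j=(n+1)^2-j^2,\qquad \chi=\sum_{p\in\Sigma}\log\frac{|t-p|}{2}.$$
Then $\partial_t\partial_{\bar t}\log\rho=2\rho$ and $b_j-b_{j+1}=2j+1$. For $\eta>0$ and $0\le j\le n$, define
$$\Phi_j=\log\frac{\|\sigma_j\|^2\|g\|^{2\varepsilon}}{\Lambda\, b_1\cdots b_j\,\rho^j}+\eta\chi .$$
We have $\Phi_0\le0$. For $j\ge1$, the function $\Phi_j$ tends to $-\infty$ at $\Sigma$ and at $|t|=R$.

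Suppose some $\Phi_j$ takes a positive value. The maximum over all $j$ and $t$ is then attained at some $j\ge1$ and an interior point $t_0\notin\Sigma$. Comparing $\Phi_j$ with its neighbours at $t_0$ gives $a_j\ge b_j\rho$ and $a_{j+1}\le b_{j+1}\rho$. Since $\log\|g\|$ is subharmonic, (3.3) yields
$$\partial_t\partial_{\bar t}\Phi_j(t_0)\ge(b_j-b_{j+1}-2j)\rho=\rho>0.$$
This is impossible at a maximum. Letting $\eta\to0$ and $R\to1$ proves (3.2).

The lower bound on $\|\sigma\|$ now gives $a_1\le\beta(1-|t|^2)^{-2}$, where $\beta=\Lambda^2(n+1)^2$. By (3.3),
$$v=\log\|\sigma\|^2-\beta\log(1-|t|^2)$$
is subharmonic outside $\Sigma$. It is locally bounded, so it extends subharmonically to $\Delta$.

Choose $R\in[1/3,1/2]$ with $|t|=R$ avoiding $\Sigma$. Let $\psi$ be holomorphic on $|t|<R$, with $\operatorname{Re}\psi$ having boundary values $\log\|g\|$. Put $\tilde g=e^{-\psi}g$, so that $\|\tilde g\|\le1$. The hypothesis and the maximum principle give, outside $\Sigma$,
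$$-\log\Lambda-2\varepsilon\log\|\tilde g\|\le v+2\varepsilon\operatorname{Re}\psi\le\log\Lambda+\beta\log(4/3).$$
By continuity, $\|\tilde g(0)\|^{-2\varepsilon}\le\Lambda^2(4/3)^\beta$. Cauchy's estimate gives $\|\tilde g'(0)\|\le3$. Finally, $\|[g]'(0)\|_{\rm FS}\le\|\tilde g'(0)\|/\|\tilde g(0)\|$. ∎

## 4. Cyclic covers over an equisingular disc

### 4.1. Construction

Consider an equisingular map to $\mathcal M$ defined on a neighbourhood of $\overline\Delta$. Let $(P,D_P,L_P)$ be the pull-back of $(\mathcal P,\mathcal D_{\mathcal P},\mathcal L_{\mathcal P})$. Let $e$ be a holomorphic frame of the pull-back of $H$.

For each $s=s_I(e)$, the set $\{s\ne0\}$ is smooth over the disc. The relative $n$-forms $\alpha$ with $\alpha^m=s$ form a finite étale cover of this set, of degree $m$. Extend it to a normal space finite over $P$ and resolve singularities. The disjoint union over $I$ is a complex manifold with a projective morphism $z:Z\to\Delta$.

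Outside a finite set $\Sigma$, the map $z$ is smooth and the étale covers are dense in its fibres. Let $\sigma$ be the tautological relative $n$-form. By (2.3), the form $\Omega=dt\wedge\sigma$ is locally square integrable, so it extends holomorphically to $Z$. Thus $\sigma$ is a section of type $(n,0)$ of the variation $R^nz_*\mathbb Q$ on $\Delta\setminus\Sigma$, and
$$\|\sigma\|^2=mF(e).\tag{4.1}$$

The classes $\theta^j\sigma$ are primitive for every relative polarization, since $\sigma$ is. Their squared Hodge norms are therefore
$$\Big|\int_{Z_t}\theta^j\sigma\cup\overline{\theta^j\sigma}\Big|.$$
In particular, they do not change when $Z$ is replaced by another smooth projective bimeromorphic model.

**Proposition 4.1.** *For all $p\in\Sigma$, $j\ge0$ and $\eta>0$, we have $\|\theta^j\sigma\|=O(|t-p|^{-\eta})$.*

### 4.2. Results used from Hodge theory

Let $\mathbb B=\mathbb B'\times U$ be a polydisc with last coordinate $t$. Let $(\mathcal N,F)$ be a direct summand of the filtered left $\mathscr D$-module underlying a polarizable mixed Hodge module on $\mathbb B$. Write $V^\bullet$ for the Kashiwara–Malgrange filtration along $t=0$. It is exhaustive and discretely indexed, and $t\partial_t-\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha$.

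**(H1)** The maps
$$t:F_pV^\alpha\to F_pV^{\alpha+1}\quad(\alpha>-1),\qquad \partial_t:F_p\operatorname{gr}_V^\alpha\to F_{p+1}\operatorname{gr}_V^{\alpha-1}\quad(\alpha<0)$$
are bijective. The filtration $F$ on each $\operatorname{gr}_V^\alpha$ is good over $\mathscr D_{\mathbb B'}$. The sum of the $\operatorname{gr}_V^\alpha$ for $-1\le\alpha<0$ corresponds to the vanishing cycles. See [Sa1, §§3.2, 3.4, 5.1] and [Sa2, §2].

**(H2)** Filtered direct images under projective morphisms of complex manifolds are strict. Their cohomology modules again underlie polarizable mixed Hodge modules. See [Sa1, 5.3.1] and [Sa2, 2.14].

**(H3)** Let $\mathbb L$ be a local system with finite monodromy on the complement of an snc divisor $G$, and let $j$ be the inclusion of that complement. Then $Rj_*\mathbb L$, suitably shifted, corresponds to a direct summand of a polarizable mixed Hodge module. Its filtered de Rham complex is represented by $\Omega^\bullet(\log G)\otimes\mathcal V$ with the stupid filtration. Here $\mathcal V$ is Deligne's extension with residues in $[0,1)$. See [Sa2, §3, especially 3.11].

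**(H4)** For a polarized rational variation on $\Delta^*$ with quasi-unipotent monodromy, sections of Deligne's extension with residues in $[0,1)$ have Hodge norm at most a power of $|\log|t||$ near $0$ [Sc, Theorem 6.6].

### 4.3. Proof of Proposition 4.1

Take $p=0$ and work over a small disc $U$, which we shrink freely. We may treat one section $s=s_I(e)$ at a time. Write $\hat s=s\cdot(dt)^m$ for the corresponding absolute pluricanonical form.

**Step 1. An acyclic complex.** We construct a complex manifold $W$, projective over $U$ and bimeromorphic to $P_U$, an snc divisor $G\subset W$, and an invertible subsheaf $\mathcal A\subset\omega_W(G)$ such that:

**(a)** $\hat s$ is a holomorphic section of $\mathcal A^m$ that vanishes on $G$;

**(b)** the derived direct image on $U$ of the complex
$$K=(\Omega_W^\bullet(\log G)\otimes\mathcal A^{-1},\ dt\wedge)$$
has zero stalk at $0$.

*Case (R).* Let $(W,G)$ be the $N$-fold fibre product of $(Y,D_Y)$, and put $\mathcal A=\omega_W(G)$. By (R) and the Künneth formula, $\hat s$ has no horizontal poles outside $G$.

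The integrals $\int_{W_t}|s|^{2/m}$ are locally bounded for general $t$, by (2.3). A vertical pole would make them unbounded. A pole of order at least $m$ along $G$ would make them infinite. This proves (a).

Since $G$ is relatively snc, $dt$ is a nowhere vanishing section of $\Omega^1_W(\log G)$. So $K$ is an exact Koszul complex, which proves (b).

*Case (T).* Let $q:W\to P_U$ be a projective log resolution that is an isomorphism outside $D_P$. Put $G=q^{-1}(D_P)_{\rm red}$.

For a local generator $\ell$ of $L_P$, the meromorphic form $\ell\cdot(dt)^r$ has no zeros or poles outside $G$. By Lemma 2.1 and Fubini's theorem,
$$|\iota_{i_1}\boxtimes\dots\boxtimes\iota_{i_N}|_h^\varepsilon\;|\ell\cdot(dt)^r|^{2/r}$$
is locally integrable for all indices and every $\varepsilon>0$. Hence the poles of $\ell\cdot(dt)^r$ have order at most $r$. We can therefore write
$$q^*L_P=\omega_W(G)^r(-E),$$
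where $E\ge0$ is supported on $G$. Define
$$\mathcal A=\omega_W(G-\lfloor E/r\rfloor),\qquad\text{so that}\quad\mathcal A^r=q^*L_P\big(r\{E/r\}\big).$$
Since $s$ vanishes on $D_P$, condition (a) holds.

For (b), by proper base change it suffices to show that $(Rq_*K)_x=0$ for every $x\in P_0$. Choose a neighbourhood $O$ of $x$ on which $L_P$ has a generator $\ell$. Embed $O$ as a closed subspace of a polydisc $\mathbb B$ with coordinates $(x_1,\dots,x_u,t)$.

Over $O$, declare the branches of $\ell^{-1/r}$ to be flat sections of $\mathcal A^{-1}$. This defines a logarithmic connection whose residues are the coefficients of $\{E/r\}$. Thus $\mathcal A^{-1}$ is Deligne's extension, with residues in $[0,1)$, of a rank-one local system $\mathbb L$ of finite order on $O\setminus D_P$.

Apply (H3), and push forward to $\mathbb B$. Let $(\mathcal N^i,F)$ be the resulting cohomology modules. They correspond to the perverse cohomology sheaves of $Rj_*\mathbb L$, where now $j:O\setminus D_P\to\mathbb B$.

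Condition (T) passes to fibre products. On a product neighbourhood, $\mathbb L$ is pulled back from the first factor, because the disc is contractible. The same then holds for $Rj_*\mathbb L$, so its vanishing cycles along $t=0$ are zero. Vanishing cycles commute with perverse cohomology, so each $\mathcal N=\mathcal N^i$ has zero vanishing cycles.

It follows that $\operatorname{gr}_V^\alpha\mathcal N=0$ unless $\alpha\in\mathbb Z_{\ge0}$. Near $x$ we therefore have $\mathcal N=V^0\mathcal N$ and $V^{>0}\mathcal N=V^1\mathcal N$. By (H1),
$$\operatorname{gr}^F\mathcal N\big/t\operatorname{gr}^F\mathcal N=\operatorname{gr}^F\operatorname{gr}_V^0\mathcal N .\tag{4.2}$$

Let $\xi=(\xi_1,\dots,\xi_u)$ and $\tau$ be the symbols of the $\partial_{x_i}$ and of $\partial_t$. The stalk $Q=(\operatorname{gr}^F\mathcal N)_x$ is finitely generated over $\mathcal O_{\mathbb B,x}[\xi,\tau]$. By (4.2) and goodness, $Q/(t,\xi)Q$ vanishes in large degrees. Hence $\tau$ is nilpotent on it, and $Q/(t,\xi,\tau-1)Q=0$.

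The module $Q/(\xi,\tau-1)Q$ is finitely generated over $\mathcal O_{\mathbb B,x}$, so Nakayama's lemma gives $Q=(\xi,\tau-1)Q$. Since $Q$ is finitely generated, its Koszul complex for the sequence $(\xi,\tau-1)$ is acyclic.

By (H2) and (H3), the modules $\operatorname{gr}^F\mathcal N^i$ are, up to a shift of index, the cohomology sheaves of
$$Rq_*\Big(\Omega_W^\bullet(\log G)\otimes\mathcal A^{-1}[\xi,\tau],\ \big(\textstyle\sum\xi_i\,dx_i+\tau\,dt\big)\wedge\Big).$$
Tensoring this complex with the finite Koszul complex of $(\xi,\tau-1)$ gives $Rq_*K$. By the preceding paragraph, its stalk at $x$ is zero. This proves (b).

**Step 2. The class of $\Omega$ vanishes.** Change the model $Z$ so that there is a holomorphic map $h:Z\to W$. By (a), the tautological $m$-th root of $h^*\hat s$ is a holomorphic section $\varsigma$ of $h^*\mathcal A$ that vanishes on $h^{-1}(G)$.

The pull-back of a logarithmic form has at most simple poles along $h^{-1}(G)$. Pull-back followed by multiplication by $\varsigma$ therefore defines a morphism of complexes
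$$K\to h_*K_Z,\qquad K_Z=(\Omega_Z^\bullet,\ dt\wedge).$$
The inclusion $\mathcal A\subset\omega_W(G)$ is a global section of the top term $K^{n+1}$. Its image is $\Omega$. By (b),
$$\text{the class of }\Omega\text{ in }(R^{n+1}z_*K_Z)_0\text{ is zero}.\tag{4.3}$$

**Step 3. The growth estimate.** Consider the Gauss–Manin system
$$\mathcal N=\mathcal H^0z_+\mathcal O_Z=R^{n+1}z_*\big(\Omega_Z^\bullet[\partial_t],\ d-\partial_t\,dt\wedge\big).$$
Index its Hodge filtration so that $F_p$ is induced by the terms $\Omega_Z^i\partial_t^l$ with $l\le p+i-n-1$. On $U\setminus\{0\}$, this is the Gauss–Manin bundle with $F_p=F^{n-p}$. There the class $[\Omega]\in F_0\mathcal N$ is $\sigma$, up to sign.

The $(n+1)$-st graded complex is $K_Z$, up to the sign of the differential. Thus (4.3) gives $\partial_t^{n+1}[\Omega]\in F_n\mathcal N$ near $0$. For $a=\partial_t^j[\Omega]$ we obtain
$$a\in F_j\mathcal N,\qquad\partial_t^{n+1}a\in F_{j+n}\mathcal N.\tag{4.4}$$

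Suppose that $a\in V^\alpha$ with $\alpha<0$. By (4.4) and the bijectivity of $\partial_t$ in (H1), its class in $\operatorname{gr}_V^\alpha$ lies in $F_{j-1}$. Subtracting an element of $F_{j-1}V^\alpha$ moves $a$ into $V^{>\alpha}$. This preserves both (4.4) and the class of $a$ in $\operatorname{gr}^F_j$.

After finitely many steps we reach a section of $F_jV^0\mathcal N$ whose graded class on $U\setminus\{0\}$ is $\pm\theta^j\sigma$. Sections of $V^0\mathcal N$ restrict to sections of Deligne's extension with residues in $[0,1)$. The norm of a graded class is at most the norm of any representative. Now (H4) proves the proposition. ∎

## 5. Proofs of Theorems A, B and C

**Proof of Theorem A.** Using automorphisms of $\Delta$, it suffices to bound $f'(0)$. By replacing $\gamma(t)$ with $\gamma(Rt)$ and letting $R\to1$, we may assume that $\gamma$ is defined near $\overline\Delta$.

Lift $f$ to a holomorphic map $g$ into $\mathbb C^{w+1}\setminus\{0\}$. This is a frame of $f^*H^{-1}$. The dual frame $e$ has $|e|_h=\|g\|^{-1}$. Apply §4.1 to $e$. By (2.3) and (4.1),
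$$(m\Lambda)^{-1}\le\|\sigma\|^2\|g\|^{2/m}\le m\Lambda .$$
Proposition 4.1 supplies the other hypothesis of Lemma 3.1. The numbers $n,m,\Lambda$ depend only on the data in §1.2, so that lemma proves the theorem. ∎

For later use, (3.2) also gives
$$\|\theta^j\sigma\|^2\le C\,|e|_h^{2/m}(1-|t|^2)^{-2j}.\tag{5.1}$$

The following lemma is a form of the classical extension theorem for normal mappings.

**Lemma 5.1.** *Let $f:(\Delta^*)^p\times\Delta^q\to\mathbb P^w$ be holomorphic. Suppose that $\|(f\circ\gamma)'(t)\|_{\rm FS}\le C/(1-|t|^2)$ for all holomorphic discs $\gamma$ in its domain. Then $f$ extends holomorphically to $\Delta^{p+q}$.*

*Proof.* We may restrict to $(\Delta^*)^{p+q}$. On each coordinate punctured disc, the hypothesis applied to the universal cover gives
$$\|f'(z)\|_{\rm FS}\le\frac{C}{|z|\log|z|^{-2}}.$$
The area of $f$ on $0<|z|<\rho$ is thus $O(1/\log\rho^{-1})$, uniformly in the other coordinates.

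A holomorphic punctured disc of finite area in $\mathbb P^w$ extends across the puncture [MS, Theorem 4.1.2]. A holomorphic disc of fixed radius and sufficiently small area has uniformly bounded derivative on the disc of half that radius [MS, Lemma 4.3.1]. Together with the displayed estimate, this bounds all partial derivatives of $f$ on $\{0<|z_i|\le R\text{ for all }i\}$, for each $R<1$.

So $f$ is Lipschitz on these sets and extends continuously. The extension is holomorphic by Riemann's extension theorem. ∎

**Proof of Theorem B.** Let $\phi:\overline S\to M$ be the finite map. Embed $\overline S$ by a very ample power $\phi^*H^l$.

Given a disc $\gamma$ in $S$, choose a lift $g$ of $\phi\circ\gamma$ as above. The frame $g^{\otimes l}$ defines a lift $g_1$ of $\gamma$ for the new embedding. Compactness of $\overline S$ shows that $\|g_1\|/\|g\|^l$ lies between two positive constants independent of $\gamma$.

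Apply Lemma 3.1 to $\sigma$ and $g_1$, with $\varepsilon=1/(ml)$. We get $\|\gamma'(t)\|_{\rm FS}\le C/(1-|t|^2)$. Summing over chains of discs gives $\operatorname{dist}_{\rm FS}\le C\,d_S$. Hence distinct points of $\overline S$ have neighbourhoods whose intersections with $S$ are at positive $d_S$-distance. This is the definition of hyperbolic embedding. The extension statement follows from Lemma 5.1. ∎

**Proof of Theorem C.** Étale locally on $M$, we can write $\mathcal M=[Q/\Gamma]$ and $M=Q/\Gamma$, with $Q$ affine and $\Gamma$ finite [AV, Lemma 2.2.3].

(1) The coarse map extends by Theorem A and Lemma 5.1. Near the origin it lifts to a chart $Q/\Gamma$. There $\xi$ consists of a $\Gamma$-torsor and an equivariant map to $Q$. The torsor becomes trivial after $z_i\mapsto z_i^{|\Gamma|}$ for $i\le p$. The resulting map to $Q$ is locally bounded, since $Q\to Q/\Gamma$ is finite. It therefore extends.

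(2) A holomorphic map between reduced varieties with algebraic graph is algebraic [Se, Proposition 8]. We use the following consequence.

(∗) *A holomorphic section of a finite morphism over a reduced variety is algebraic.*

Indeed, over each irreducible component of the base, the image of the section is an irreducible component of the preimage. So its graph is algebraic.

First let the source $Y$ be a reduced affine scheme. Choose a resolution of $Y$ and a projective snc compactification of that resolution. By (1), the coarse map extends to this compactification, so it is algebraic there by GAGA. The graph of $Y\to M$ is the image of an algebraic graph under a proper map. Hence $Y\to M$ is algebraic.

Pass to an étale cover $Y'\to Y$ that maps into charts $Q/\Gamma$. The corresponding torsors are algebraic by the Riemann existence theorem. Their maps to $Q$ are algebraic by (∗). Thus $Y'\to\mathcal M$ is algebraic.

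The descent isomorphism on $Y'\times_YY'$ is a holomorphic section of a finite Isom scheme. It is algebraic by (∗), so the map descends to $Y$. For a general reduced stack, apply the same descent argument to a smooth affine atlas, checking (∗) étale locally.

(3) Apply Theorem A to the discs $t\mapsto t_0+Rt$ and let $R\to\infty$. ∎

## 6. Proof of Theorem D

We use the theorem of Campana–Păun [CP, Theorem 7.11]: if $(\overline V,\partial)$ is a projective snc pair and some positive tensor power of $\Omega^1_{\overline V}(\log\partial)$ contains a big line bundle, then $K_{\overline V}+\partial$ is big. The passage from a curvature estimate to bigness is in the spirit of [BC].

We may assume that $\dim V>0$. After a proper birational modification, we may also assume that $V$ is quasi-projective. Choose a projective snc compactification $(\overline V,\partial)$. By Theorem C, the coarse map extends to $\overline V$. The pull-back of $H$, still denoted by $H$, is big.

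Choose a dense Zariski open subset $V^\circ\subset V$ on which $H$ has a frame $e$. Shrink it so that the cyclic covers defined by the $s_I(e)$ have a smooth projective model in which they are fibrewise dense. As in §4.1, we obtain a polarized variation on $V^\circ$ and a nonzero section $\sigma$ of type $(n,0)$.

Write $\theta_v$ for the Higgs field in the direction $v$. Let $j\ge0$ be maximal such that $v\mapsto\theta_v^j\sigma$ is not identically zero on $TV^\circ$. The operators $\theta_v$ commute, so polarizing the identity $\theta_v^{j+1}\sigma=0$ gives $\theta_{v'}\theta_v^j\sigma=0$ for all $v,v'$. By (3.1), applied along discs in $TV^\circ$, the function
$$\Phi(v)=\log\|\theta_v^j\sigma\|^2$$
is plurisubharmonic on $TV^\circ$.

Let $\gamma:\Delta\to V$ be any disc with $\gamma(0)\in V^\circ$. Near $0$, the construction of §4.1 for $\gamma$ is the pull-back of the present one, up to a change of model and of frame. Multiplying $e$ by a unit $\varphi$ multiplies $\sigma$ locally by $\varphi^{1/m}$. Therefore (5.1) gives
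$$\|\theta_v^j\sigma\|^2\le C\,|e|_h^{2/m}\kappa_V(v)^{2j},$$
where $\kappa_V$ is the Kobayashi–Royden pseudometric.

Fix a smooth Hermitian norm $|v|$ on $T_{\overline V}(-\log\partial)$. Comparison with the Poincaré metrics of punctured polydisc charts gives $\kappa_V(v)\le C|v|$. Let $\mathbf P$ be the bundle of lines in $T_{\overline V}(-\log\partial)$. Then
$$\Psi=\Phi-\tfrac1m\log|e|_h^2-j\log|v|^2$$
is a function on $\mathbf P|_{V^\circ}$ that is bounded above and not identically $-\infty$. For the Chern forms of the chosen metrics, it satisfies
$$j\,c_1(\mathcal O_{\mathbf P}(1))-\tfrac1m\,c_1(H)+dd^c\Psi\ge0.$$
Being bounded above, $\Psi$ extends to a quasi-plurisubharmonic function on $\mathbf P$ satisfying the same inequality. Hence $j\,\mathcal O_{\mathbf P}(1)-\frac1mH$ is pseudo-effective.

Write $H\sim_{\mathbb Q}H_0+E_0$, with $H_0$ ample and $E_0$ effective. For small rational $\epsilon>0$, the class $\epsilon\,\mathcal O_{\mathbf P}(1)+\frac1mH_0$ is ample on $\mathbf P$. Adding the two classes and $\frac1mE_0$ shows that $\mathcal O_{\mathbf P}(1)$ is big.

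By Kodaira's lemma, some positive symmetric power of $\Omega^1_{\overline V}(\log\partial)$ contains an ample line bundle. The Campana–Păun theorem shows that $K_{\overline V}+\partial$ is big. Park's conjecture follows from Lemma 1.2(2). ∎
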